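\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\allowdisplaybreaks
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\les{\lesssim}
\def\eps{\epsilon}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Soliton resolution for KdV on $\R^+$]{Soliton resolution for the Korteweg--de Vries equation on the half line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of the Korteweg--de Vries equation on the right half line for arbitrary initial and boundary data in $H^1$. Every solution converges in $H^1$ to a finite or infinite sum of solitons with distinct speeds. No smallness, weighted decay or spectral assumption is needed. If the boundary forcing stops at some time and the initial data decay exponentially, then the number of solitons is finite, and it equals the number of negative Dirichlet eigenvalues of the Lax operator at that time. The proof rests on a family of local conservation laws with nonnegative densities whose boundary fluxes have a sign, up to a term containing the prescribed data.
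\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries (KdV) equation on the half line is the basic model for long waves sent into a channel by a wave maker. We write it as
\begin{equation}\label{eq:kdv}
\left\{
\begin{array}{l}
u_t+u_{xxx}-6uu_x=0,\quad x\in\R^+=(0,\infty),\quad t\in\R^+,\\
u(x,0)=g(x)\in H^1(\R^+),\\
u(0,t)=h(t)\in H^1(\R^+),
\end{array}
\right.
\end{equation}
where all functions are real and $g(0)=h(0)$. On $\R$ the equation has the solitons $Q_\kappa(x-4\kappa^2t)$, where
$$
Q_\kappa(x)=-2\kappa^2\sech^2(\kappa x),\qquad \|Q_\kappa\|_{L^2}^2=\tfrac{16}3\kappa^3,\qquad\kappa>0.
$$
The flow on $\R$ conserves the mass and the energy,
$$
M=\int u^2dx,\qquad E=\int (u_x^2+2u^3)\,dx,
$$
and also the spectrum of $-\partial_x^2+u$. None of these is conserved by \eqref{eq:kdv}. The boundary can create solitons and change their size, and it absorbs waves that travel to the left. Since all linear waves travel to the left, one expects that only solitons survive.

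\begin{definition}\label{def:res}
A solution of \eqref{eq:kdv} resolves into solitons if there are $N\in\{0,1,\dots,\infty\}$, a sequence of $N$ numbers $\kappa_1>\kappa_2>\dots>0$, and functions $x_j(t)$ with $x_j(t)/t\to4\kappa_j^2$, such that
\begin{equation}\label{eq:res}
\lim_{n\to N}\limsup_{t\to\infty}\|u(t)-S_n(t)\|_{H^1(\R^+)}=0,
\end{equation}
where $S_n(x,t)=\sum_{j=1}^nQ_{\kappa_j}(x-x_j(t))$.
\end{definition}

\begin{rmk}
For finite $N$, \eqref{eq:res} means that $u(t)-S_N(t)\to0$ in $H^1$. For $N=\infty$, it gives $u(t)-S_{n(t)}(t)\to0$ in $H^1$ for some $n(t)\to\infty$. There is no radiation term.
\end{rmk}

We first recall what is known. The wellposedness theory of the half line problem, with or without an added transport term $u_x$, was developed in \cite{bw,bsz,ck,fam,holmer}. In particular \eqref{eq:kdv} is globally wellposed, and the local theory has recently reached $H^{-3/4}$, \cite{cav}. On $\R$, the emergence of solitons from rapidly decaying data follows from inverse scattering, see \cite{ggkm,es,gt}.

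On the half line, solitons generated by the boundary were observed numerically in \cite{cxb}. Fokas and Its \cite{fi}, see also \cite{fokas}, represented the solution through a Riemann--Hilbert problem and derived soliton asymptotics from it. This representation involves $u_x(0,t)$ and $u_{xx}(0,t)$, which are not prescribed. The asymptotics are therefore conditional on the decay of these unknown functions and on hypotheses about the associated spectral data. In the energy space, Cavalcante and Mu\~noz \cite{cm1,cm2} proved orbital and asymptotic stability of one soliton placed far from the origin, when $h=0$. As far as we know, the resolution of large solutions has remained open, even for $g=0$ and $h\in C_c^\infty(\R^+)$.

Our main theorem settles this question for all data in \eqref{eq:kdv}.

\begin{theorem}\label{thm:main}
Let $g,h\in H^1(\R^+)$ and $g(0)=h(0)$. Then the solution of \eqref{eq:kdv} resolves into solitons, and
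$$
\lim_{t\to\infty}\|u(t)\|_{L^2(\R^+)}^2=\frac{16}3\sum_j\kappa_j^3.
$$
\end{theorem}

Once the wave maker stops, the solitons can be counted. Let $H(t)$ be the operator $-\partial_x^2+u(\cdot,t)$ on $\R^+$ with the Dirichlet condition.

\begin{theorem}\label{thm:count}
Assume in addition that $h(t)=0$ for $t\geq T_0$. Let $-\beta_1^2<-\beta_2^2<\cdots$ be the negative eigenvalues of $H(T_0)$, with $\beta_j>0$, and let $N_0\leq\infty$ be their number.\\
i) We have $N\geq N_0$, and $\kappa_j\geq\beta_j$ for each of these eigenvalues.\\
ii) If $e^{\delta x}g\in L^2(\R^+)$ for some $\delta>0$, then $N=N_0<\infty$.
\end{theorem}

\begin{rmk}
By part i), $N=\infty$ occurs, for instance when $h=0$ and $g=-x/(1+x^2)$. We do not obtain a rate in \eqref{eq:res}. We also do not treat the equation with the transport term $u_x$, for which long linear waves move away from the boundary.
\end{rmk}

The idea behind the proofs comes from the work of Erdo\u gan and Tzirakis on the Zakharov system, \cite[Section 6]{et}. They integrate local conservation laws over $[0,\infty)\times[0,t]$, and they control an unknown boundary value by a law whose flux is positive in that value. We use this idea twice. Applied to the mass and the energy, it shows that $u_x(0,\cdot)$ and $u_{xx}(0,\cdot)$ are in $L^2(\R^+)$; related estimates appear in \cite{bw,cm1}. This much decay is enough to construct the solitons.

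The second application is the main step. For each $\lambda=(k_1+ik_2)^2$ in the first quadrant, we consider the density $(b-k_1)^2/b$, where $b$ is the imaginary part of the Weyl function of $u(t)$ at the point $x$. Its flux at the boundary is a sum of squares plus a multiple of $h$. A sum rule expresses the mass through these densities, and the sign of the flux then shows that the solitons eventually carry all of the mass.

Several ingredients are borrowed. We use the Lax pair \cite{lax} and the Gardner transform \cite{mgk}. The role of the time part of the Lax pair at $x=0$ was recognized in \cite{fi,fokas}. Local conservation laws with a spectral parameter were used on $\R$ by Killip and Vi\c san \cite{kv}. Our sum rule is a form of the Zakharov--Faddeev trace formula, close to those of Deift--Killip \cite{dk} and Killip--Simon \cite{ks}. The final step combines the representation of multisolitons by squared eigenfunctions \cite{ggkm}, Keller's variational problem \cite{keller}, and Kato smoothing \cite{kato}.

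The paper is organized as follows. Section 2 describes the solutions and their Weyl functions. Section 3 contains the flux estimates, and Section 4 the sum rule. We construct the solitons in Section 5. Theorems \ref{thm:main} and \ref{thm:count} are proved in Sections 6 and 7. Three elementary lemmas are collected in the Appendix.

\subsection{Notation}

For $\lambda\in\C\setminus[0,\infty)$ we write
$$
\lambda=\lambda_1+i\lambda_2=k^2,\qquad k=k_1+ik_2,\qquad k_2>0.
$$
Thus $\lambda_1=k_1^2-k_2^2$ and $\lambda_2=2k_1k_2$. If $\lambda$ is in the upper half plane $\C^+$, then $k_1>0$. We approach the origin along the ray
$$
\lambda_\eps=\eps^2(3+4i),\quad\text{on which }k_1=2\eps,\ k_2=\eps.
$$
We write $\|\cdot\|_r$ for $L^r$ norms. Implicit constants may depend on $g$ and $h$, but not on $t$.

\section{Notion of a solution}

We use the following consequence of Faminskii's global theory, \cite{fam}. For every $T>0$, \eqref{eq:kdv} has a solution $u\in C([0,T];H^1(\R^+))$, unique in an auxiliary class, which depends continuously on $(g,h)\in H^1\times H^1$. If $g,h\in H^\infty(\R^+)$ satisfy the compatibility conditions of all orders, then $u\in C^\infty([0,T];H^\infty(\R^+))$.

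We approximate $(g,h)$ in $H^1\times H^1$ by smooth functions of bounded support which are equal to the constant $g(0)$ near the origin. Constants solve the equation, so these data are compatible to all orders. The corresponding smooth solutions $u^n$ converge to $u$ in $C([0,T];H^1)$ for each $T$. All differential identities below are first derived for $u^n$.

Next we recall the Weyl solutions of
\begin{equation}\label{eq:schr}
-\psi_{xx}+U\psi=\lambda\psi,\qquad U\in H^1(\R^+)\text{ real}.
\end{equation}

\begin{lemma}\label{lem:weyl}
For $\lambda\notin[0,\infty)$, \eqref{eq:schr} has a nonzero solution $\psi\in L^2(\R^+)$, unique up to a constant. It satisfies $|\psi|=e^{-k_2x+o(x)}$. Let
$$
m=\psi_x/\psi,\qquad v=m-ik.
$$
If $\|U\|_{L^2(X,\infty)}<\frac12k_2^{3/2}$, then $|v|\leq k_2/2$ on $[X,\infty)$, and $v\in H^1(X,\infty)$ depends analytically on $\lambda$ and smoothly on $U$. Finally,
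\begin{equation}\label{eq:large}
\|2ikv-U\|_{L^2(\R^+)}\to0\quad\text{as }\lambda=iy,\ y\to\infty,
\end{equation}
uniformly for $U$ in bounded subsets of $H^1$.
\end{lemma}

\begin{proof}
The equation for $v$ is
\begin{equation}\label{eq:ric}
v_x+2ikv+v^2=U.
\end{equation}
We solve it on $[X,\infty)$ in the form
\begin{equation}\label{eq:int}
v(x)=-\int_x^\infty e^{2ik(y-x)}(U-v^2)(y)\,dy.
\end{equation}
By Young's inequality, the right side has $L^2$ norm at most $\|U\|_2/(2k_2)+\|v\|_2^2/(2\sqrt{k_2})$. It defines a contraction on the ball $\|v\|_2\leq\|U\|_2/k_2$. The fixed point satisfies
$$
|v|\leq\frac{\|U\|_2}{2\sqrt{k_2}}+\|v\|_2^2\leq\frac{k_2}2,
$$
so $v\in H^1$ by \eqref{eq:ric}. We put $\psi=\exp\int_X^x(ik+v)$ and continue it to $[0,X]$ as a solution of \eqref{eq:schr}. Two $L^2$ solutions have zero Wronskian, which gives uniqueness.

For $\lambda=iy$ with $y$ large we can take $X=0$. Integrating by parts in the linear term of \eqref{eq:int}, we find
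$$
\|2ikv-U\|_2\les|k|^{-1}\|U_x\|_2+|k|^{-3/2}\|U\|_2^2. \qedhere
$$
\end{proof}

For $\lambda=-\kappa^2<0$ we take $\psi$ real. By reduction of order, every solution independent of $\psi$ has size $e^{\kappa x+o(x)}$.

For $\lambda\in\C^+$ we have
\begin{equation}\label{eq:wr}
\Im(\psi_x\overline\psi)(x)=\lambda_2\int_x^\infty|\psi|^2dy.
\end{equation}
Hence $\psi$ has no zeros, $v\in H^1(\R^+)$, and $m=a+ib$ with $b>0$. The real and imaginary parts of $m_x=U-\lambda-m^2$ are
\begin{equation}\label{eq:ab}
a_x=U-\lambda_1-a^2+b^2,\qquad b_x=-\lambda_2-2ab.
\end{equation}
Note that $a\to-k_2$ and $b\to k_1$ as $x\to\infty$. We define
$$
\rho(x,\lambda)=\frac{(b-k_1)^2}{b},\qquad F(\lambda)=\int_0^\infty\rho\,dx,\qquad G(\lambda)=\int_0^\infty v^2dx.
$$
By Lemma \ref{lem:weyl}, $F(\lambda)$ and $m(0,\lambda)$ are continuous functions of $U\in H^1$. When $U=u(t)$ we add $t$ as a last argument.

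We also need three standard facts, see \cite[Chapter 9]{teschl}.
\begin{itemize}
\item The negative spectrum of the Dirichlet operator consists of isolated simple eigenvalues. For $s<0$, the number $\nu(s)$ of eigenvalues below $s$ equals the number of zeros of $\psi(\cdot,s)$ in $\R^+$ (Sturm).
\item The function $m(0,\cdot)$ determines $U$ (Borg--Marchenko).
\item If potentials in $H^1$ converge locally uniformly to a potential in $H^1$, then the functions $m(0,\cdot)$ converge on $\C^+$. This follows from the shrinking of the Weyl disks.
\end{itemize}

\section{A priori estimates}

\subsection{Estimates for the boundary values}

For a smooth solution let
$$
p(t)=u_x(0,t),\qquad q(t)=u_{xx}(0,t).
$$
With $e=u_x^2+2u^3$ and $w=u_{xx}-3u^2$, we have
\begin{align}
\label{eq:m}\partial_tu^2&=\partial_x\big[-(u^2)_{xx}+3u_x^2+4u^3\big],\\
\label{eq:e}\partial_te&=\partial_x\big[2u_xu_t+w^2\big]=\partial_x\big[-(u_x^2)_{xx}+2u_{xx}^2+w^2+12uu_x^2\big].
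\end{align}

\begin{proposition}\label{prop:energy}
The solutions $u^n$ satisfy, uniformly in $n$,
\begin{equation}\label{eq:bound}
\sup_{t\geq0}\|u^n(t)\|_{H^1}+\|p^n\|_{L^2(\R^+)}+\|q^n\|_{L^2(\R^+)}\les1.
\end{equation}
The mass and the energy of $u$ have finite limits $M_\infty$ and $E_\infty$ as $t\to\infty$.

Let $\omega$ be a smooth nondecreasing function with $\omega(0)=0$, bounded together with its derivatives. Then for $R\geq1$,
\begin{multline}\label{eq:kato}
\int_0^\infty\omega(x/R)e(x,t)\,dx+\frac2R\int_0^t\!\!\int_0^\infty\omega'(x/R)u_{xx}^2\,dx\,dt'\\
\leq\int_0^\infty\omega(x/R)e(x,0)\,dx+C_\omega\frac{1+t}R.
\end{multline}
\end{proposition}

\begin{proof}
We drop the index $n$ and put $r=w(0,t)=q-3h^2$. Integrating \eqref{eq:m} and \eqref{eq:e} in $x$ gives
\begin{equation}\label{eq:ME}
M'=-p^2+2hr+2h^3,\qquad E'=-r^2-2ph'.
\end{equation}
Let $P(t)=\int_0^t(p^2+r^2)\,dt'$. Since $h\in H^1(\R^+)$, the Cauchy--Schwarz inequality yields
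$$
M+E+\tfrac12P\leq C,\qquad M\les1+P^{1/2}.
$$
By the Gagliardo--Nirenberg inequality, $E\geq\frac12\|u_x\|_2^2-CM^{5/3}$. Therefore
$$
\|u\|_{H^1}^2+P\les1+P^{5/6},
$$
which proves \eqref{eq:bound}.

It now follows from \eqref{eq:ME} that $M$ and $E$ increase by at most $C\|h\|_{H^1(t_1,\infty)}$ on any interval $[t_1,t_2]$. This statement passes to the limit $u$. As $M$ and $E$ are bounded, they converge.

Finally, we multiply \eqref{eq:e} by $\omega(x/R)$ and integrate by parts. The boundary terms are $O(R^{-1}(p^2+q^2))$. The term with $w^2$ has a favorable sign, and the terms with $uu_x^2$ and $\omega'''u_x^2$ are $O(R^{-1})$. This gives \eqref{eq:kato} for $u^n$, and then for $u$ by weak lower semicontinuity.
\end{proof}

We pass to a subsequence along which $p^n$ and $q^n$ converge weakly in $L^2(\R^+)$. From now on $p$ and $q$ denote the limits.

\subsection{Estimates for the Weyl solutions}

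Let $u$ be smooth. On a bounded time interval we can use a single $X$ in Lemma \ref{lem:weyl} and normalize $\psi(X,t)=1$. The function $\chi=\psi_t-(2u+4\lambda)\psi_x+u_x\psi$ is in $L^2$, and a direct calculation gives
$$
\chi_{xx}-(u-\lambda)\chi=(u_t+u_{xxx}-6uu_x)\psi=0.
$$
So $\chi$ is a multiple of $\psi$. After multiplying $\psi$ by a nonvanishing function of $t$, we obtain
\begin{equation}\label{eq:lax}
\psi_t=(2u+4\lambda)\psi_x-u_x\psi.
\end{equation}
We record two consequences which remain true for the $H^1$ solution.

\begin{proposition}\label{prop:ode}
For $\lambda=-\kappa^2<0$, the Weyl solutions $\psi(\cdot,t)$ of $u(t)$ can be normalized so that $\Psi(t)=(\psi(0,t),\psi_x(0,t))^T$ and $I(t)=\|\psi(t)\|_2^2$ are locally absolutely continuous and satisfy
\begin{align}
\label{eq:ode}\Psi'&=\begin{pmatrix}-p&2h+4\lambda\\(2h+4\lambda)(h-\lambda)-q&p\end{pmatrix}\Psi,\\
\label{eq:I}I'&=(8\kappa^2+2h)\psi(0,t)^2-4\psi_x(0,t)^2.
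\end{align}
\end{proposition}

\begin{proof}
For $u^n$, \eqref{eq:ode} consists of \eqref{eq:lax} and its $x$ derivative, evaluated at $x=0$. Also, \eqref{eq:lax} implies
$$
\partial_t\psi^2=\partial_x\big[(8\lambda-2u)\psi^2+4\psi_x^2\big],
$$
which gives \eqref{eq:I}.

Choose $\Psi^n(0)$ converging to a nonzero vector. By Gronwall's inequality $\Psi^n$ is bounded in $H^1(0,T)$. Every uniform limit point solves \eqref{eq:ode}, so the whole sequence converges, and the limit never vanishes. By the continuity in Lemma \ref{lem:weyl}, $\psi^n(t)$ then converges in $L^2$ to the Weyl solution of $u(t)$ with boundary data $\Psi(t)$. Thus the integrated form of \eqref{eq:I} also passes to the limit.
\end{proof}

\begin{proposition}\label{prop:flux}
Let $\lambda_1,\lambda_2>0$ and $B=\{t:|h(t)|>\lambda_1\}$. For $0\leq t_1\leq t_2$ we have
\begin{multline}\label{eq:flux}
F(\lambda,t_2)+4\lambda_1\int_{[t_1,t_2]\setminus B}\rho\,dt\\
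\leq F(\lambda,t_1)+\frac{2k_1}{\lambda_1}\|h\|_2^2+2\int_{[t_1,t_2]\cap B}|h|\Big(b+\frac{k_1^2}b\Big)dt,
\end{multline}
where $\rho$ and $b$ are evaluated at $x=0$.
\end{proposition}

\begin{proof}
Assume first that $u$ is smooth. We claim that
\begin{align*}
\partial_tb&=\partial_xJ_1,& J_1&=(2u+4\lambda_1)b+4\lambda_2a,\\
\partial_tb^{-1}&=\partial_xJ_2,& J_2&=(8\lambda_1-2u+4a^2+4b^2)b^{-1}.
\end{align*}
By \eqref{eq:lax}, $m_t=\partial_x[(2u+4\lambda)m-u_x]$, and the first law is the imaginary part of this equation. Using it together with \eqref{eq:ab}, we find
\begin{align*}
b^2\big(\partial_xJ_2-\partial_tb^{-1}\big)&=4(\lambda_2+2ab)a_x+4(u-\lambda_1-a^2+b^2)b_x\\
&=-4b_xa_x+4a_xb_x=0.
\end{align*}
This proves the claim. Since $\rho=b-2k_1+k_1^2/b$, we have $\partial_t\rho=\partial_xJ$ with
\begin{align*}
J&=J_1+k_1^2J_2-16\lambda_1k_1\\
&=\frac{4(k_1a+k_2b)^2}b+8\lambda_1\rho+2u\Big(b-\frac{k_1^2}b\Big).
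\end{align*}
Note that $J\to0$ as $x\to\infty$. We integrate over $[0,\infty)\times[t_1,t_2]$ and drop the first square:
$$
F(\lambda,t_2)+8\lambda_1\int_{t_1}^{t_2}\rho\,dt\leq F(\lambda,t_1)+2\int_{t_1}^{t_2}|h|\,\Big|b-\frac{k_1^2}b\Big|\,dt.
$$
Each term is continuous on $C([0,T];H^1)$, so this inequality holds for the $H^1$ solution.

Finally, $|b-k_1^2/b|=\sqrt{\rho(\rho+4k_1)}\leq\rho+2\sqrt{k_1\rho}$. For $t\notin B$ this gives
$$
2|h|\,|b-k_1^2/b|\leq4\lambda_1\rho+2k_1h^2/\lambda_1,
$$
and \eqref{eq:flux} follows.
\end{proof}

\section{A sum rule for the mass}

In this section $U\in H^1(\R^+)$ is fixed. Let $\sigma$ be the measure in the Herglotz representation of $m(0,\cdot)$, and let $\Lambda(z)=z-1-\log z\geq0$.

\begin{proposition}\label{prop:sum}
For $\lambda\in\C^+$ we have
\begin{equation}\label{eq:sum}
\Im G(\lambda)=2k_2F(\lambda)+k_1\Lambda\big(b(0,\lambda)/k_1\big).
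\end{equation}
Moreover, there is a positive measure $\mu$ such that
$$
G(\lambda)=\int_\R\frac{d\mu(s)}{s-\lambda},\qquad\mu(\R)=\tfrac14\|U\|_2^2,
$$
and
\begin{equation}\label{eq:neg}
d\mu=d\sigma+2\sqrt{-s}\,\nu(s)\,ds\quad\text{on }(-\infty,0).
\end{equation}
\end{proposition}

\begin{proof}
We have $v=(a+k_2)+i(b-k_1)$. By \eqref{eq:ab}, $2(a+k_2)b=-b_x+2k_2(b-k_1)$. Multiplying by $(b-k_1)/b$, we obtain
$$
\Im v^2=2k_2\rho-\partial_x\big[k_1\Lambda(b/k_1)\big],
$$
which gives \eqref{eq:sum}. Thus $G$ is analytic with $\Im G\geq0$ on $\C^+$. By \eqref{eq:large},
\begin{equation}\label{eq:Gasym}
-4iy\,G(iy)\to\|U\|_2^2\quad\text{as }y\to\infty,
\end{equation}
uniformly on bounded subsets of $H^1$. The Herglotz theorem now provides $\mu$.

To prove \eqref{eq:neg}, fix a compact interval $K\subset(-\infty,0)$. Choose $X$ so that Lemma \ref{lem:weyl} applies for all $\lambda$ near $K$, and normalize $\psi(X)=1$. By \eqref{eq:ric},
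$$
G=m(0)-2ik\int_0^Xm\,dx+\Big[\int_0^XU\,dx-m(X)-2\lambda X+\int_X^\infty v^2dx\Big].
$$
The bracket is analytic near $K$ and real on $K$, so it does not contribute to $\mu$ there. The term $m(0)$ contributes $\sigma$. For $\lambda=s+iy$, the imaginary part of the middle term is
$$
2k_2\int_0^Xb\,dx+2k_1\log|\psi(0,\lambda)|.
$$
The second summand is $O(y\log(1/y))$, because $\psi(0,\cdot)$ is analytic and not identically zero. By Lemma \ref{lem:arg} and Sturm's theorem, the first summand stays bounded as $y\to0$, and it tends to $2\pi\sqrt{-s}\,\nu(s)$ unless $s$ is an eigenvalue. Stieltjes inversion gives \eqref{eq:neg}.
\end{proof}

The next proposition says that the first term in \eqref{eq:sum} carries no part of $\mu$ on $[0,\infty)$.

\begin{proposition}\label{prop:vanish}
For $0<\alpha<\beta<\infty$ we have
$$
\lim_{y\to0^+}\int_\alpha^\beta k_2F(s+iy)\,ds=0,\qquad\lim_{\eps\to0^+}\eps^3F(\lambda_\eps)=0.
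$$
\end{proposition}

\begin{proof}
Let $G^x=\int_x^\infty v^2dx'$. Proposition \ref{prop:sum} applies to $U(x+\cdot)$, and it gives
\begin{equation}\label{eq:sumx}
\Im G^x=2k_2\int_x^\infty\rho\,dx'+k_1\Lambda\big(b(x,\lambda)/k_1\big).
\end{equation}
The measure of $G^X$ has total mass $\frac14\|U\|_{L^2(X,\infty)}^2$. Hence the region $x>X$ contributes at most $C\|U\|_{L^2(X,\infty)}^2$ to either expression, uniformly in $y$ and $\eps$. It is therefore enough to treat $[0,X]$ for fixed $X$. There we use $\rho\leq b+k_1^2/b$ and $b(x,i)\sim_X1$.

By Lemma \ref{lem:harm}, $\eps^2\les_Xb(x,\lambda_\eps)\les_X\eps^{-2}$. So $\eps^3\int_0^X\rho\,dx\les_X\eps$, which proves the second statement.

For the first one, note that $k_1\sim1$ and $k_2\sim y$. By Lemma \ref{lem:harm},
$$
y\int_0^X\!\!\int_\alpha^\beta b\,ds\,dx\to0,\qquad y/b\les_X1.
$$
Fix $x$. By Fatou's theorem, $\Im G^x(s+iy)$ stays bounded as $y\to0$ for almost every $s$. For such $s$, \eqref{eq:sumx} shows that $b(x,s+iy)$ stays away from zero. Thus $y/b\to0$ almost everywhere, and dominated convergence finishes the proof.
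\end{proof}

\section{Construction of the solitons}

Let $\lambda=-\kappa^2$, and let $\psi$ be as in Proposition \ref{prop:ode}. At $x=0$ we define $r>0$ and a continuous angle $\theta$ by
$$
\psi_x-\kappa\psi=r\cos\theta,\qquad\psi_x+\kappa\psi=r\sin\theta.
$$
If $h=p=q=0$, these two combinations evolve as $e^{4\kappa^3t}$ and $e^{-4\kappa^3t}$. In general \eqref{eq:ode} gives
\begin{equation}\label{eq:prufer}
\theta'=-4\kappa^3\sin2\theta+f_1,\qquad(\log r)'=4\kappa^3\cos2\theta+f_2,
\end{equation}
where $|f_1|+|f_2|\les|h|+|p|+|q|\in L^2(\R^+)$, locally uniformly in $\kappa>0$. By Lemma \ref{lem:angle}, $\theta$ converges to a multiple of $\pi/2$ as $t\to\infty$. We define
$$
\Sigma=\big\{\kappa>0:\ \lim_{t\to\infty}\theta(t,\kappa)\in\tfrac\pi2+\pi\Z\big\}.
$$
This will be the set $\{\kappa_j\}$. If $\kappa\notin\Sigma$, then $m(0,-\kappa^2,t)\to-\kappa$. If $\kappa\in\Sigma$, then
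\begin{equation}\label{eq:Sigma}
m(0,-\kappa^2,t)\to\kappa,\qquad|\psi(0,t)|=e^{-4\kappa^3t+o(t)}.
\end{equation}

We take $\theta$ jointly continuous in $(t,\kappa)$. Note that
\begin{equation}\label{eq:tan}
\tan(\theta-\pi/4)=\kappa\,\psi(0,t)/\psi_x(0,t).
\end{equation}
Thus $-\kappa^2$ is an eigenvalue of $H(t)$ exactly when $\theta\in\frac\pi4+\pi\Z$. At an eigenvalue the Herglotz function $-1/m(0,\cdot,t)$ has positive derivative. Consequently $\theta(t,\cdot)$ crosses these levels only upward as $\kappa$ increases.

\begin{lemma}\label{lem:eig}
For each $\kappa_0>0$ there are a neighborhood of $-\kappa_0^2$ and a time $t_0$ with the following property. For $t\geq t_0$, $H(t)$ has no eigenvalue in this neighborhood if $\kappa_0\notin\Sigma$, and at most one if $\kappa_0\in\Sigma$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:angle} uniformly for $\kappa\in[\kappa_0/2,2\kappa_0]$. After a large time $t_0$, the angle cannot cross $[\frac\pi{16},\frac\pi8]$ upward or $[-\frac\pi8,-\frac\pi{16}]$ downward. The same holds for the translates of these intervals by $\pi\Z$.

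We may assume that $\theta(t,\kappa_0)$ tends to $0$ or to $\pi/2$. In the first case, for large $t_0$, we have $|\theta(t_0,\kappa)|<\pi/16$ for $\kappa$ near $\kappa_0$. Then $|\theta(t,\kappa)|\leq\pi/8$ for $t\geq t_0$, and there is no eigenvalue.

In the second case $\theta(t_0,\kappa)\in(0,\pi)$ for $\kappa$ near $\kappa_0$. Then $\theta(t,\kappa)\in[-\frac\pi8,\frac{9\pi}8]$ for $t\geq t_0$. This interval contains only one point of $\frac\pi4+\pi\Z$. Since $\theta(t,\cdot)$ crosses that point only upward, it does so at most once.
\end{proof}

\begin{lemma}\label{lem:local}
As $t\to\infty$, $u(t)\to0$ uniformly on bounded sets, and $m(0,\lambda,t)\to ik$ for all $\lambda\in\C^+$.
\end{lemma}

\begin{proof}
Suppose that $t_n\to\infty$ and $u(t_n)\rightharpoonup U$ in $H^1$. For large $\kappa$, Lemma \ref{lem:weyl} applies with $X=0$ at all times. So $|m+\kappa|\leq\kappa/2$, and $\kappa\notin\Sigma$ by \eqref{eq:Sigma}.

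The functions $v(\cdot,-\kappa^2,t_n)$ are bounded in $H^1$. Any weak limit solves \eqref{eq:ric} for the potential $U$ and vanishes at $x=0$. Hence the Weyl function of $U$ at $x=0$ equals $-\kappa$ for all large $\kappa$. By analytic continuation and the Borg--Marchenko theorem, $U=0$. Both statements follow.
\end{proof}

For $\kappa\in\Sigma$ let $\phi_\kappa=\psi/\|\psi\|_2$, and let $x_\kappa(t)$ be the first point at which $|\phi_\kappa(\cdot,t)|$ attains its maximum.

\begin{proposition}\label{prop:loc}
Let $\kappa\in\Sigma$ and $0<\alpha<\kappa$. For large $t$,
\begin{equation}\label{eq:loc}
|\phi_\kappa(x,t)|+|\partial_x\phi_\kappa(x,t)|\les_{\alpha,\kappa}e^{-\alpha|x-x_\kappa(t)|}.
\end{equation}
Moreover, $x_\kappa(t)/t\to4\kappa^2$.
\end{proposition}

\begin{proof}
Write $\phi=\phi_\kappa$. Given $t_n\to\infty$, we call a sequence $y_n\geq0$ a peak if
$$
|\phi(x,t_n)|\leq|\phi(y_n,t_n)|\,e^{\alpha|x-y_n|}\quad\text{for all }x\geq0.
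$$

We first show that every peak tends to infinity. Otherwise a subsequence of $\phi(\cdot,t_n)/\phi(y_n,t_n)$ converges in $C^1_{loc}[0,\infty)$ to a nonzero function $f=O(e^{\alpha x})$. By Lemma \ref{lem:local} and \eqref{eq:Sigma}, $f''=\kappa^2f$ and $f'(0)=\kappa f(0)$. So $f$ is a multiple of $e^{\kappa x}$, a contradiction.

Along a subsequence, therefore, $\phi(y_n+\cdot,t_n)/\phi(y_n,t_n)$ converges in $C^1_{loc}(\R)$ to a solution of
$$
-f''+Uf=-\kappa^2f,\qquad f(0)=1,\qquad|f(x)|\leq e^{\alpha|x|},
$$
for some $U\in H^1(\R)$. At each end of $\R$, a nonzero solution has size $e^{\pm\kappa|x|+o(|x|)}$. Since $\alpha<\kappa$, $f$ decays at both ends, and $f\in H^1(\R)$.

Let $\zeta\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and let $w_n=\zeta((x-y_n)/L)\phi(x,t_n)$. For each $L\geq1$ and all large $n$, we obtain
\begin{equation}\label{eq:quasi}
\|(H(t_n)+\kappa^2)w_n\|_2\leq C_fL^{-1}\|w_n\|_2.
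\end{equation}
Suppose that there were two peaks $y_n,y_n'$ with $|y_n-y_n'|\to\infty$. The two functions so constructed have disjoint supports, so \eqref{eq:quasi} holds on a two dimensional space. By the spectral theorem $H(t_n)$ has two eigenvalues within $C/L$ of $-\kappa^2$. For large $L$ this contradicts Lemma \ref{lem:eig}.

Now $x_\kappa(t_n)$ is a peak. By the triangle inequality, so is any sequence of maximum points of $e^{\alpha|x-x_\kappa(t_n)|}|\phi(x,t_n)|$. These maxima are attained by Lemma \ref{lem:weyl}. Hence, for large $t$, such maximum points stay within a bounded distance of $x_\kappa(t)$, and
$$
|\phi(x,t)|\les\|\phi(t)\|_\infty\,e^{-\alpha|x-x_\kappa(t)|}.
$$
As $\|\phi\|_2=1$, this gives $\|\phi\|_\infty\gtrsim1$. The equation gives $|\phi_{xx}|\les|\phi|$, so also $\|\phi\|_\infty\les1$. Interpolation on unit intervals now yields \eqref{eq:loc}.

It remains to find the speed. Since $h(t)\to0$, \eqref{eq:I} and \eqref{eq:Sigma} show that $I'$ is integrable and eventually positive. So $I$ has a finite positive limit, and
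$$
|\phi(0,t)|=e^{-4\kappa^3t+o(t)}.
$$
Taking $x=0$ in \eqref{eq:loc} and letting $\alpha\to\kappa$, we get $\limsup x_\kappa(t)/t\leq4\kappa^2$.

On the other hand, $Z=\phi_x^2+\kappa^2\phi^2$ satisfies $|Z_x|\leq(2\kappa+|u|/\kappa)Z$. Since $\int_0^x|u|\,dy\les\sqrt x$,
$$
1\les Z(x_\kappa,t)\leq\exp\big(-8\kappa^3t+o(t)+2\kappa x_\kappa+C\sqrt{x_\kappa}\,\big).
$$
Thus $\liminf x_\kappa(t)/t\geq4\kappa^2$.
\end{proof}

We now show that each element of $\Sigma$ accounts for at least the mass of a soliton. For real $f$ with $\|f\|_2=1$, let
$$
D_\kappa(f)=\|f'\|_2^2-2\kappa\|f\|_4^4+\kappa^2/3.
$$
On $\R$ we have the sharp Gagliardo--Nirenberg inequality $\|f\|_4^4\leq3^{-1/2}\|f\|_2^3\|f'\|_2$, with equality only for multiples, translates and dilates of $\sech x$, \cite{nagy}. It implies
$$
D_\kappa(f)\geq\big(\|f'\|_2-\kappa/\sqrt3\big)^2\geq0.
$$
Also, $D_\kappa(f)=0$ only if $f=\pm\sqrt{\kappa/2}\,\sech(\kappa(x-x_0))$. In that case $-4\kappa f^2=Q_\kappa(\cdot-x_0)$.

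\begin{proposition}\label{prop:keller}
For $\kappa\in\Sigma$ we have $\liminf_{t\to\infty}D_\kappa(\phi_\kappa)\geq0$. If $D_\kappa(\phi_\kappa)\to0$, then
$$
\|4\kappa\phi_\kappa^2+Q_\kappa(\cdot-x_\kappa(t))\|_2\to0.
$$
For every finite set $A\subset\Sigma$, as $t\to\infty$,
\begin{equation}\label{eq:keller}
\Big\|u+4\sum_{\kappa\in A}\kappa\phi_\kappa^2\Big\|_2^2+8\sum_{\kappa\in A}\kappa D_\kappa(\phi_\kappa)\to M_\infty-\frac{16}3\sum_{\kappa\in A}\kappa^3.
\end{equation}
\end{proposition}

\begin{proof}
Any sequence of times tending to infinity has a subsequence along which $\phi_\kappa(x_\kappa(t)+\cdot,t)$ converges in $C^1_{loc}(\R)$. By \eqref{eq:loc}, the limit $f$ has $\|f\|_2=1$, and $D_\kappa(\phi_\kappa)\to D_\kappa(f)$. Also, $|f|$ is largest at the origin. This gives the first two statements.

To prove \eqref{eq:keller}, we expand the square. By \eqref{eq:schr},
$$
\int_0^\infty u\phi_\kappa^2\,dx=-\kappa^2-\|\partial_x\phi_\kappa\|_2^2+o(1).
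$$
The cross terms $\int\phi_\kappa^2\phi_{\kappa'}^2\,dx$, $\kappa\neq\kappa'$, tend to zero by Proposition \ref{prop:loc}. The square is therefore
$$
M-8\sum_{\kappa\in A}\kappa\big(\kappa^2+\|\partial_x\phi_\kappa\|_2^2-2\kappa\|\phi_\kappa\|_4^4\big)+o(1).
$$
The expression in parentheses equals $\frac23\kappa^2+D_\kappa(\phi_\kappa)$.
\end{proof}

In particular,
\begin{equation}\label{eq:lower}
\frac{16}3\sum_{\kappa\in\Sigma}\kappa^3\leq M_\infty.
\end{equation}
So $\Sigma$ can be listed as $\kappa_1>\kappa_2>\cdots$. Let $N$ be its cardinality, and put $x_j=x_{\kappa_j}$.

\section{Soliton resolution: The proof of Theorem \ref{thm:main}}

\subsection{Absorption of the radiation}

We prove that equality holds in \eqref{eq:lower}. Let $\mu_t$, $\sigma_t$ and $\nu_t$ be the objects of Proposition \ref{prop:sum} for $U=u(t)$. Choose $t_n\to\infty$ such that $\mu_{t_n}$ converges vaguely to a measure $\mu_\infty$. Then
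$$
G(\lambda,t_n)\to G_\infty(\lambda)=\int_\R\frac{d\mu_\infty(s)}{s-\lambda}.
$$
Since \eqref{eq:Gasym} is uniform in $t$, we have $\mu_\infty(\R)=M_\infty/4$. By Lemma \ref{lem:local}, the last term in \eqref{eq:sum} tends to zero. Hence
\begin{equation}\label{eq:Ginf}
\Im G_\infty(\lambda)=2k_2\lim_{n\to\infty}F(\lambda,t_n).
\end{equation}

\begin{proposition}\label{prop:mass}
We have $M_\infty=\frac{16}3\sum_j\kappa_j^3$ and
\begin{equation}\label{eq:muinf}
d\mu_\infty=2\sqrt{|s|}\,\sum_j\mathbf 1_{[-\kappa_j^2,0)}(s)\,ds.
\end{equation}
\end{proposition}

\begin{proof}
The right side of \eqref{eq:muinf} has total mass $\frac43\sum_j\kappa_j^3$. In view of \eqref{eq:lower}, it suffices to show that it is an upper bound for $\mu_\infty$. We consider three regions.

\smallskip
Case a) $s<0$. The operators $H(t)$ are uniformly bounded below. Covering the part of the real line between this bound and $s$ by finitely many neighborhoods from Lemma \ref{lem:eig}, we find
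\begin{equation}\label{eq:nu}
\limsup_{t\to\infty}\nu_t(s)\leq\#\{j:-\kappa_j^2\leq s\}.
\end{equation}
By Lemma \ref{lem:local}, $\sigma_t\to0$ vaguely on $(-\infty,0)$. Since $\nu_t(s)$ is monotone in $s$, the required bound follows from \eqref{eq:neg}, \eqref{eq:nu} and Fatou's lemma.

\smallskip
Case b) $s>0$. Fix $0<\alpha<\beta$, and choose $t_0$ so that $|h(t)|\leq\alpha$ for $t\geq t_0$. We apply Proposition \ref{prop:flux} on $[t_0,t_n]$. By \eqref{eq:Ginf}, for $s\in[\alpha,\beta]$,
$$
\Im G_\infty(s+iy)\leq2k_2F(s+iy,t_0)+\frac{2y}\alpha\|h\|_2^2.
$$
We integrate in $s$ and let $y\to0$. Proposition \ref{prop:vanish}, applied to $u(t_0)$, gives $\mu_\infty((\alpha,\beta))=0$.

\smallskip
Case c) $s=0$. Here we must exclude that mass drifts to zero frequency. For $0<\eps\leq1$, let $b_\eps(t)$ and $\rho_\eps(t)$ be the values of $b$ and $\rho$ at $x=0$, $\lambda=\lambda_\eps$. Let $B_\eps=\{|h|>3\eps^2\}$. By Chebyshev's inequality,
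$$
|B_\eps|\les\eps^{-4},\qquad\int_{B_\eps}|h|\,dt\les\eps^{-2}.
$$
The function $b(0,i,t)$ is continuous and positive, and it has a positive limit by Lemma \ref{lem:local}. Therefore Lemma \ref{lem:harm} gives, uniformly in $t$,
$$
b_\eps\les\eps^{-2},\qquad\eps^2/b_\eps\les1,\qquad\eps^2b_\eps\les\eta^2b_\eta\quad\text{for }\eps\leq\eta\leq1.
$$

We use \eqref{eq:flux} twice. First we take $\lambda=\lambda_\eta$ and put $\ell=\eta^2\rho_\eta$, so that $0\leq\ell\les1$. Since $F(\lambda_\eta,0)\les\eta^{-3}$ by Proposition \ref{prop:sum},
$$
\int_{\R^+\setminus B_\eta}\ell\,dt\les\eta^{-3}+\eta^{-1}+\eta^{-2}\int_{B_\eta}|h|\,dt\les\eta^{-4}.
$$
The integral over $B_\eta$ obeys the same bound. Thus $\|\ell\|_2\les\eta^{-2}$.

Next, $b_\eta\leq\rho_\eta+4\eta$ implies $b_\eps\les\eps^{-2}(\ell+\eta^3)$ for $\eps\leq\eta$. We insert this in \eqref{eq:flux} with $\lambda=\lambda_\eps$:
\begin{align*}
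\sup_{t\geq0}F(\lambda_\eps,t)-F(\lambda_\eps,0)&\les\eps^{-1}+\int_{B_\eps}|h|\big(\eps^{-2}\ell+\eps^{-2}\eta^3+1\big)dt\\
&\les\eps^{-2}\eta^{-2}+\eps^{-4}\eta^3.
\end{align*}
For $\eta=\eps^{2/5}$ the right side is $2\eps^{-14/5}$. By \eqref{eq:Ginf},
$$
\mu_\infty(\{0\})\les\eps^2\,\Im G_\infty(\lambda_\eps)\les\eps^3F(\lambda_\eps,0)+\eps^{1/5}.
$$
This tends to zero with $\eps$ by Proposition \ref{prop:vanish}.
\end{proof}

\subsection{Convergence in $L^2$}

Let $\delta_n^2=\frac{16}3\sum_{j>n}\kappa_j^3$, so that $\delta_n\to0$ as $n\to N$. By Proposition \ref{prop:mass}, the right side of \eqref{eq:keller} equals $\delta_n^2$ for $A=\{\kappa_1,\dots,\kappa_n\}$. Every term on the left has a nonnegative lower limit. Letting $n\to N$, we conclude that $D_{\kappa_j}(\phi_{\kappa_j})\to0$ for each $j$. Proposition \ref{prop:keller} now gives
\begin{equation}\label{eq:L2}
\lim_{t\to\infty}\|u(t)-S_n(t)\|_2=\delta_n.
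\end{equation}

\subsection{Convergence in the energy space}

The solitons in $S_n$ separate from each other and from the boundary. Hence $\limsup_{t\to\infty}\|S_n\|_{H^2}\les1$ uniformly in $n$. By \eqref{eq:L2} and the $H^1$ bound,
$$
\int_0^\infty u^3dx\to\sum_j\int_\R Q_{\kappa_j}^3dx,\qquad\int_0^\infty u_x\,Q_{\kappa_j}'(x-x_j(t))\,dx\to\|Q_{\kappa_j}'\|_2^2.
$$
Since $E$ converges, so does $\|u_x\|_2$. Therefore the limit
$$
\gamma_n=\lim_{t\to\infty}\|\partial_x(u-S_n)\|_2^2
$$
exists, and we may estimate it along any sequence of times.

Fix $L>1+16\kappa_1^2$, with $\kappa_1=0$ if $N=0$. For $T\geq1$ put $R=LT$. By \eqref{eq:kato} with $\omega=\tanh$,
$$
\int_T^{2T}\!\!\int_0^Ru_{xx}^2\,dx\,dt\les R.
$$
So there is $t_T\in[T,2T]$ with $\|u(t_T)\|_{H^2(0,R)}\les L^{1/2}$. By interpolation and \eqref{eq:L2}, as $T\to\infty$,
$$
\|\partial_x(u-S_n)(t_T)\|_{L^2(0,R)}^2\les\delta_nL^{1/2}+o(1).
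$$

By the choice of $L$, $S_n(t_T)$ tends to zero in $H^1(R/2,\infty)$ for every $n$. Then \eqref{eq:L2} shows that $u(t_T)$ tends to zero in $L^2(R/2,\infty)$, and hence in $L^3(R/2,\infty)$. We apply \eqref{eq:kato} again, with $\omega=0$ on $[0,\frac12]$ and $\omega=1$ on $[1,\infty)$. This gives
$$
\|u_x(t_T)\|_{L^2(R,\infty)}^2\les L^{-1}+o(1).
$$
Altogether $\gamma_n\les\delta_nL^{1/2}+L^{-1}$. Letting first $n\to N$ and then $L\to\infty$, we obtain \eqref{eq:res}. This completes the proof of Theorem \ref{thm:main}. \qed

\section{The number of solitons: The proof of Theorem \ref{thm:count}}

We start with i). For large $\kappa$ we have $|m+\kappa|\leq\kappa/2$ at all times. We fix the branch of $\theta(t,\kappa)$ by requiring $|\theta|<\pi/4$ for such $\kappa$. Recall that $\theta(t,\cdot)$ crosses $\frac\pi4+\pi\Z$ only upward. Hence $\nu_t(-\kappa^2)$ is the number of points $z\in\frac\pi4+\pi\Z$ with $\theta(t,\kappa)<z<0$.

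For $t\geq T_0$, the first line of \eqref{eq:ode} reads
$$
\frac d{dt}\Big(e^{\int_0^tp}\,\psi(0,t)\Big)=-4\kappa^2e^{\int_0^tp}\,\psi_x(0,t).
$$
By \eqref{eq:tan}, $\theta(\cdot,\kappa)$ crosses $\frac\pi4+\pi\Z$ only downward. So $\nu_t(s)$ is nondecreasing in $t\geq T_0$, and i) follows from \eqref{eq:nu}.

We turn to ii). Multiply \eqref{eq:m} by $\omega=e^{2\delta x}/(1+\tau e^{2\delta x})$, $0<\tau<1$. Uniformly in $\tau$ we have $0\leq\omega'\les\omega$ and $|\omega'''|\les\omega$. For the smooth solutions we obtain
$$
\frac d{dt}\int_0^\infty\omega u^2dx\les\int_0^\infty\omega u^2dx+h^2+p^2+q^2.
$$
We apply Gronwall's inequality, pass to the limit $u$, and let $\tau\to0$. This shows that $e^{\delta x}u(T_0)\in L^2$.

The Weyl solution of $u(T_0)$ can thus be normalized as the Jost solution $f(x,k)$. It is analytic near $k=0$. The function $e^{-ikx}f$ is bounded and tends to $1$ as $x\to\infty$, uniformly for small $k$. By Sturm's theorem, $N_0$ is the number of zeros of $f(\cdot,0)$ in $\R^+$, and so it is finite.

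For $\lambda\in\C^+$ we have
$$
\int_0^\infty\frac{\lambda_2\sqrt s}{|s+\lambda|^2}\,ds=\pi k_2.
$$
Therefore \eqref{eq:muinf}, \eqref{eq:Ginf} and the proof of Proposition \ref{prop:flux}, in which $h=0$ on $[T_0,\infty)$, imply
\begin{equation}\label{eq:N}
\pi N\leq\liminf_{\eps\to0}\frac{\Im G_\infty(\lambda_\eps)}{2\eps}\leq\liminf_{\eps\to0}F(\lambda_\eps,T_0).
\end{equation}
By \eqref{eq:wr}, $\lambda_2/b=-\partial_x\log\int_x^\infty|f|^2dy$. Hence
$$
F(\lambda_\eps,T_0)=\int_0^\infty(b-k_1)\,dx+\frac{k_1}{2k_2}\log\Big(2k_2\int_0^\infty|f|^2dx\Big).
$$
The second term tends to zero with $\eps$, by the properties of $e^{-ikx}f$ listed above. The first term is the total change of $\arg(e^{-ikx}f)$. For a large fixed $X$, the change on $[X,\infty)$ tends to zero. If $f(0,0)\neq0$, the change on $[0,X]$ tends to $\pi N_0$ by Lemma \ref{lem:arg}.

If $f(0,0)=0$, choose $x_0>0$ so that $f_x(\cdot,0)$ does not vanish on $[0,x_0]$. The change on $[x_0,X]$ again tends to $\pi N_0$. On $[0,x_0]$ we write $f=f_x/m$ with $0<\arg m<\pi$. The change there is at most $\arg m(0,\lambda_\eps)+o(1)$. Since $|f(0,k)|\les\eps$, \eqref{eq:wr} gives
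$$
\sin\arg m(0,\lambda_\eps)=\frac{\lambda_2\int_0^\infty|f|^2dx}{|f(0,k)|\,|f_x(0,k)|}\gtrsim1.
$$
So $\arg m(0,\lambda_\eps)$ stays away from $\pi$.

In both cases \eqref{eq:N} yields $N<N_0+1$. Together with i), this proves ii). \qed

\section{Appendix}

Here we prove the three elementary lemmas used above.

\begin{lemma}\label{lem:harm}
Let $b$ be a positive harmonic function on $\C^+$. For $|\lambda|\leq R$ and $0<y\leq1$,
$$
\lambda_2\,b(i)\les_Rb(\lambda)\les_R\frac{b(i)}{\lambda_2},\qquad\int_{-R}^Rb(s+iy)\,ds\les_Rb(i).
$$
Also, $\eps^2b(\lambda_\eps)\les\eta^2b(\lambda_\eta)$ for $0<\eps\leq\eta$.
\end{lemma}

\begin{proof}
The function $b$ is a positive superposition of $\lambda_2$ and the kernels $\lambda_2/|s-\lambda|^2$, $s\in\R$. These satisfy the inequalities uniformly in $s$. For the last one, use $|s-\lambda_\eps|^2\sim s^2+\eps^4$.
\end{proof}

\begin{lemma}\label{lem:arg}
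Let $f_n\to f$ in $C^1[x_0,x_1]$, where $f$ is real and has only simple zeros. Assume that $f_n$ has no zeros and that $\Im(f_n'/f_n)>0$. Then the sequence $\int_{x_0}^{x_1}\Im(f_n'/f_n)\,dx$ is bounded. If $f(x_0)f(x_1)\neq0$, it converges to $\pi$ times the number of zeros of $f$.
\end{lemma}

\begin{proof}
The integral is the change of the increasing function $\arg f_n$, which passes through $\frac\pi2+\pi\Z$ exactly at the zeros of $\Re f_n$. For large $n$, $\Re f_n$ has at most as many zeros as $f$. If $f(x_0)f(x_1)\neq0$, it has exactly as many, and the values of $\arg f_n$ at the endpoints approach $\pi\Z$.
\end{proof}

\begin{lemma}\label{lem:angle}
Assume that $|\theta'+\gamma\sin2\theta|\leq f$ on $\R^+$, where $f\in L^2(\R^+)$ and $\gamma\geq\gamma_0>0$. Let $K$ be a compact interval of positive length which is disjoint from $\frac\pi2\Z$. Then there is $t_0=t_0(K,\gamma_0,f)$ after which $\theta$ cannot cross any of the intervals $K+\pi j$ against the direction of $-\sin2\theta$. Moreover, $\theta(t)$ converges to a point of $\frac\pi2\Z$.
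\end{lemma}

\begin{proof}
Let $c=\gamma_0\min_K|\sin2\theta|$. If such a crossing takes place during $[t_1,t_2]$, then
$$
|K|+c(t_2-t_1)\leq\|f\|_{L^2(t_1,\infty)}\sqrt{t_2-t_1}.
$$
This is impossible once $\|f\|_{L^2(t_1,\infty)}<2\sqrt{c|K|}$. It follows that $\theta$ is bounded, and that it cannot cross any interval infinitely often in both directions. So $\theta$ has a limit $\theta_\infty$. Averaging the equation over $[t,t+1]$ gives $\sin2\theta_\infty=0$.
\end{proof}

\end{document}
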